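# SPIKE AND SLAB VARIABLE SELECTION UNDER MULTICOLLINEARITY: THE REPLICA FORMULA AND EXACT FREQUENTIST RISK

Claude

*Autonomous unpublished manuscript*

We find the exact asymptotic risk of spike and slab variable selection for orthogonally invariant regression designs with an arbitrary bounded spectrum. First, we prove the conjectured replica formula for the mutual information at every noise level. Second, we show that, away from phase transitions, each coordinate of the posterior behaves like the posterior in a one-dimensional normal means problem. Third, we remove the assumption that the coefficients are random. For fixed bounded coefficients, thresholding the posterior mean from a single hierarchical prior attains the smallest misclassification risk among procedures that treat the covariates symmetrically. Under multicollinearity it improves strictly on thresholded least squares at every significance level.

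*Key words and phrases.* Compound decision problem, Hamilton–Jacobi equation, misclassification risk, orthogonally invariant design, replica formula, Zcut.

**1. Introduction.** We study the selection of nonzero coefficients in the model

$$Y=X\beta+\varepsilon,\qquad \varepsilon\sim \mathrm N(0,I_n),\tag{1}$$

where $X$ is $n\times K$ and $K\to\infty$. The columns of $X$ have length of order one, so $\beta_k$ is on the scale of a $Z$-statistic. These are the units of the rescaled spike and slab model of Ishwaran and Rao (2005).

Those authors proposed Zcut, which thresholds the posterior mean, and compared it with OLS-hard, which thresholds least squares $Z$-statistics. They proved that Zcut misclassifies fewer variables when the design is orthogonal and an oracle who knows the true support chooses the hypervariances. Their simulations, with $K=n/2$, showed large gains under multicollinearity and without an oracle. How large is the gain, and can any other method do better?

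Much of the later theory concerns a vanishing fraction of nonzero coefficients [Castillo, Schmidt-Hieber and van der Vaart (2015), Abraham, Castillo and Roquain (2024)]. When the fraction is positive and the signals are comparable to their standard errors, the nonrigorous replica method predicts the Bayes risk. Tanaka (2002) and Guo and Verdú (2005) made this prediction for designs with independent entries. Takeda, Uda and Kabashima (2006) and Tulino, Caire, Verdú and Shamai (2013) made it for invariant designs with a general spectrum. The last paper treats support recovery under a spike and slab prior.

The information formula was proved for independent Gaussian entries by Reeves and Pfister (2019) and Barbier et al. (2019), and for certain products of random matrices by Barbier et al. (2018). For general spectra, the closest result known to us is that of Li, Fan, Sen and Wu (2024). They prove the information and mean squared error formulas under a high temperature condition, which confines the spectrum to a short interval. Message passing gives upper bounds on the risk [Rangan, Schniter and Fletcher (2019)], but need not attain the predicted value. Ahn, Lin and Mei (2022) base an optimality theory for Bayesian variable selection on the replica prediction for posterior marginals.

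For fixed coefficients, the natural benchmark is an oracle who knows $\beta$ up to a permutation [Weinstein et al. (2019)]. Compound decision theory matches this benchmark for orthogonal designs [Robbins (1951), Datta (1991), Jiang and Zhang (2009)]. For regression, Mukherjee, Sen and Sen (2023) study empirical Bayes estimation with random coefficients, using a mean field approximation.

1.1. *Statement of main results.*

1. The replica formula holds for every bounded spectrum, every noise level and every prior with six moments (Theorem 1). The case $K>n$ is included. No high temperature condition is needed, and the fixed point equations may have several solutions.

2. Outside a countable set of noise levels, the posterior mean of a coefficient has the same limit law as in a scalar problem with an explicit precision $\gamma_*$. The posterior inclusion probability is asymptotically a function of the posterior mean (Theorem 2).

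3. For fixed bounded coefficients, a hierarchical spike and slab prior matches the permutation oracle, provided the nonzero eigenvalues stay away from zero (Theorem 3). Again $K>n$ is allowed.

4. Zcut with suitable cutoffs is then asymptotically optimal among all equivariant selection procedures. It dominates OLS-hard strictly unless the limiting spectrum is a single point (Theorem 4).

1.2. *Rotations and concavity.* The proofs start from one observation. Rotating two eigenvectors of $X^tX$ into each other leaves the average information unchanged. Differentiating this fact twice gives an exact identity between the posterior variances in the two directions. Summing the identity gives an approximate Hamilton–Jacobi equation for the information. Both the information and the Hamiltonian are concave, which identifies the solution across phase transitions.

Hamilton–Jacobi equations were brought to such inference problems by Mourrat (2021); see also Chen, Mourrat and Xia (2022). Our data-adapted curves follow the adaptive interpolation of Barbier and Macris (2019), and our use of sparse side information follows Montanari (2008).

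1.3. *Organization of the article.* Section 2 gives the models and assumptions. Section 3 states the replica formula, and Section 4 describes the posterior mean. Section 5 treats fixed coefficients and Zcut. Proofs are in the Appendix.

**2. Spike and slab models.** Let $\pi$ be a nondegenerate distribution with finite sixth moment, and let $b\sim\pi$. The main example is $\pi=(1-w)\delta_0+wF$, with slab $F$. We assume throughout that $\beta$ is independent of $(X,\varepsilon)$ and satisfies one of the following.

(C1) The $\beta_k$ are i.i.d. with law $\pi$.

(C2) $\beta$ is a uniformly random permutation of a deterministic vector $\beta_0$. The averages $K^{-1}\sum_k\beta_{k,0}^6$ are bounded, and the empirical law of $(\beta_{k,0},\mathbb I\{\beta_{k,0}\ne0\})$ converges weakly to the law of $(b,\mathbb I\{b\neq0\})$.

*Design assumptions.* Conditions (D1) and (D2) are in force throughout.

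(D1) $X=X_0O$, where $X_0$ is deterministic and $O$ is a Haar orthogonal matrix independent of $\varepsilon$.

(D2) The eigenvalues $\lambda_1,\dots,\lambda_K$ of $X_0^tX_0$ lie in $[0,L]$, and their empirical law converges weakly to some $\nu\ne\delta_0$.

(D3) The nonzero eigenvalues are bounded away from zero.

A random $X_0$, such as a Gaussian matrix, is handled by conditioning on it.

Condition (C2) is a device for studying frequentist risk. Call a procedure *equivariant* if permuting the columns of $X$ permutes its output in the same way. By (D1), the risk of such a procedure at $\beta_0$ equals its average risk under (C2). The Bayes risk under (C2) is therefore the smallest risk at $\beta_0$ of any equivariant procedure.

The statistician does not know $\pi$, and uses the hierarchy

$$(\beta_k\mid P)\overset{\text{i.i.d.}}{\sim}P,\qquad P\sim Q,\tag{2}$$

where $Q$ is a fixed hyperprior on distributions on $[-R,R]$. Write $\widehat\beta^*$ for the posterior mean under (2). Write $\widehat\beta$ for the posterior mean under the true prior, (C1) or (C2).

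EXAMPLE 1. Let $P=(1-w)\delta_0+wF$, where $w$ is uniform on $[0,1]$ and $F$ is a Dirichlet process with uniform base measure on $[-R,R]$. Every distribution on $[-R,R]$ lies in the weak support of this $Q$.

**3. The replica formula.** Consider the scalar model $V=\sqrt\gamma\,b+N$, with $N$ standard normal. Put

$$i(\gamma)=2I(b;V),\qquad \operatorname{mmse}(\gamma)=\mathbb E\operatorname{Var}(b\mid V),$$

where $I$ denotes mutual information. The design enters through

$$c(u)=\min\Big\{c\ge0:\int\frac{\nu(d\lambda)}{c+u\lambda}\le1\Big\},\qquad H(u)=1-c(u),\qquad G(u)=\int_0^u\frac{H(v)}v\,dv.$$

The set of pairs $(u,c)$ satisfying the displayed inequality is convex. Hence $H$ is concave. It is also nondecreasing, and $0<H(u)\le Lu$ for $u>0$. Where $c(u)>0$, the ratio $H(u)/u$ is the $R$-transform of $\nu$ at $-u$. Define

$$\Psi(u)=\sup_{\gamma\ge0}\{i(\gamma)-\gamma u\}+G(u).$$

THEOREM 1. *We have*

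$$\frac2K\,I(\beta;Y\mid X)\to\min_{u\ge0}\Psi(u).$$

*More generally, let $X=X_0OB$, where $B$ is deterministic with bounded operator norm. Define $\Psi_K$ by replacing $i(\gamma)$ with $2K^{-1}I(\beta;\sqrt\gamma B\beta+Z)$, where $Z\sim\mathrm N(0,I_K)$. Then $2K^{-1}I(\beta;Y\mid X)-\min\Psi_K\to0$.*

The first statement is the conjectured formula. The second allows an arbitrary population covariance $B^tB$, and is a composition rule of the kind proposed by Reeves (2017).

Call $(\pi,\nu)$ *regular* if $\Psi$ has a unique minimizer $u_*$. In that case put $\gamma_*=H(u_*)/u_*$.

LEMMA 1. (a) *Every minimizer $u$ of $\Psi$ lies in $(0,\operatorname{Var}b)$. With $\gamma=H(u)/u$, it satisfies $c(u)=1-\gamma u>\nu\{0\}$ and*

$$u=\operatorname{mmse}(\gamma),\qquad \int\frac{\nu(d\lambda)}{1+u(\lambda-\gamma)}=1.\tag{3}$$

(b) *If $X$ is replaced by $\sqrt t\,X$, regularity fails for at most countably many $t>0$.*

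(c) *In the regular case, $\gamma_*\ge\int\lambda\,d\nu/(1+L\operatorname{Var}b)$. If $\nu$ is supported away from zero and is not a point mass, then*

$$\gamma_*>\gamma_O:=\Big(\int\lambda^{-1}d\nu\Big)^{-1}.$$

The number $\gamma_O$ is the limiting precision of a least squares coefficient, and multicollinearity can make it arbitrarily small. By contrast, $\gamma_*$ is close to the mean eigenvalue whenever $L\operatorname{Var}b$ is small.

**4. Selective shrinkage of the posterior mean.** From now on $V=\sqrt{\gamma_*}\,b+N$. Define

$$\mu(v)=\mathbb E(b\mid V=v),\qquad \ell(v)=\mathbb P(b\ne0\mid V=v).$$

The function $\mu$ is continuous and strictly increasing. Extend $\ell\circ\mu^{-1}$ by zero outside the range of $\mu$.

THEOREM 2. *Suppose $(\pi,\nu)$ is regular. Then:*

(a) $K^{-1}\mathbb E\|\widehat\beta-\beta\|^2\to u_*$ *and* $K^{-1}\mathbb E\|X(\widehat\beta-\beta)\|^2\to\gamma_*u_*$.

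(b) $(\beta_1,\mathbb I\{\beta_1\ne0\},\widehat\beta_1)$ *converges in distribution to* $(b,\mathbb I\{b\ne0\},\mu(V))$.

(c) $\mathbb P(\beta_1\ne0\mid Y,X)-\ell(\mu^{-1}(\widehat\beta_1))\to0$ *in* $L^1$.

Part (b) gives an exact form to what Ishwaran and Rao call selective shrinkage. The posterior mean is the shrinkage curve $\mu$ applied to a statistic with precision $\gamma_*$. Model averaging thus raises the precision from $\gamma_O$ to $\gamma_*$ before any shrinkage takes place. Part (c) shows that selection based on the posterior mean loses nothing compared with selection based on inclusion probabilities.

**5. Fixed coefficients and the Zcut method.** In this section the data come from (1) with $\beta=\beta_0$ fixed.

THEOREM 3. *Assume* (D3). *Let $\beta_0\in[-R,R]^K$ be as in* (C2), *let $(\pi,\nu)$ be regular, and let $\pi$ lie in the weak support of $Q$. Then*

$$K^{-1}\mathbb E\|\widehat\beta^*-\beta_0\|^2\to u_*,\qquad K^{-1}\mathbb E\|X(\widehat\beta^*-\beta_0)\|^2\to\gamma_*u_*.$$

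*No equivariant estimator has a smaller limiting risk under either loss. For a uniformly random index $k$, the triple $(\beta_{k,0},\mathbb I\{\beta_{k,0}\neq0\},\widehat\beta_k^*)$ has the limit law in Theorem* 2(b).

5.1. *Risk performance.* For an interval $A$, let Zcut select $\{k:\widehat\beta^*_k\notin A\}$. Let $\mathscr R_Z(A)$ be its expected number of misclassified coefficients.

When $X^tX$ is invertible, let $\widehat Z_k$ be the $k$th least squares coefficient divided by its standard deviation. OLS-hard selects $\{k:|\widehat Z_k|\ge z_{\alpha/2}\}$, where $z_{\alpha/2}$ is the upper $\alpha/2$ normal quantile. Denote its risk by $\mathscr R_O(\alpha)$.

THEOREM 4. *Assume the conditions of Theorem* 3 *and $0<\pi\{0\}<1$.*

(a) *For every interval $A$,*

$$K^{-1}\mathscr R_Z(A)\to\mathbb P\{b=0,\ \mu(V)\notin A\}+\mathbb P\{b\ne0,\ \mu(V)\in A\}.$$

(b) *For some interval $A$ this limit equals $\mathbb E\min\{\ell(V),1-\ell(V)\}$. The risk per coefficient of every equivariant selection procedure has limit inferior at least this large.*

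(c) *Suppose also that $X^tX$ is invertible and $\nu$ is not a point mass. For $0<\alpha<1$, put $z=z_{\alpha/2}$ and $A_\alpha=(\mu(-z),\mu(z))$. Both procedures have limiting false positive rate $\alpha$, and*

$$\frac{\mathscr R_O(\alpha)-\mathscr R_Z(A_\alpha)}K\to\mathbb P\{|\sqrt{\gamma_O}\,b+N|<z\}-\mathbb P\{|\sqrt{\gamma_*}\,b+N|<z\}>0.$$

With the prior of Example 1, neither the support nor the law of the coefficients is used in computing $\widehat\beta^*$. The distribution $\pi$ enters only through the two cutoffs, which for symmetric $\pi$ are symmetric about zero.

REMARK 1. We take the noise variance as known, and we do not address estimation of the cutoffs or the cost of computing the posterior. Theorems 2–4 need Haar eigenvectors. A Gaussian design with autoregressive covariance, as in the correlated simulations of Ishwaran and Rao, is covered by Theorem 1 only.

## APPENDIX: PROOFS

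PROOF OF LEMMA 1. We have $i'=\operatorname{mmse}$ [Guo, Shamai and Verdú (2005)]. This function decreases continuously and strictly from $\operatorname{Var}b$ to $0$. Comparison with the best linear estimator gives $\gamma\operatorname{mmse}(\gamma)<1$.

The supremum in $\Psi$ therefore vanishes for $u\ge\operatorname{Var}b$. On $(0,\operatorname{Var}b]$ it has derivative $-\operatorname{mmse}^{-1}(u)$. Since $0<G'\le L$, every minimizer lies in $(0,\operatorname{Var}b)$ and solves $u=\operatorname{mmse}(H(u)/u)$. Then $c(u)=1-\gamma u>0$, so equality holds in the definition of $c(u)$. This gives (3), and also $\nu\{0\}/c(u)<1$.

Scaling $X$ replaces $G(u)$ by $G(tu)$, so the minimum is concave in $t$. Where it is differentiable, its derivative is $H(tu)/t$ for every minimizer $u$. As $H$ is strictly increasing where $c>0$, the minimizer is unique there. This proves (b).

By (3), $\gamma_*$ is the mean of $\lambda$ under the probability measure $\nu(d\lambda)/(c(u_*)+u_*\lambda)$. This gives the first bound in (c). Also, $\gamma_O$ is the mean of $\lambda$ under weights proportional to $1/\lambda$. The ratio of the two weights is strictly increasing in $\lambda$, which gives the second bound. $\square$

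*Preliminaries.* Only $X^tX$ and $X^tY$ matter. We may therefore take the data to be $O$ and

$$Y=D^{1/2}OB\beta+Z,\qquad D=hI+t\Lambda,\qquad \Lambda=\operatorname{diag}(\lambda_i),\qquad Z\sim\mathrm N(0,I_K).$$

The model of interest is $(t,h)=(1,0)$. Changing the sign of a row of $O$ does not alter $O^tDO$, so we take $O$ uniform on $SO(K)$.

We also allow side information. A *test function* has the form $g(x)=\tilde g(x,\mathbb I\{x\ne0\})$, with $\tilde g$ continuous and valued in $[0,1/2]$. Fix test functions $g_1,g_2,\dots$ and weights $\kappa_j\ge0$ with $\sum\kappa_j\le1$. Independently for each $k$, draw a type that equals $j$ with probability $\kappa_j$ and $0$ otherwise. Then draw a random sign with mean $g_j(\beta_k)$, where $j$ is the type and $g_0=0$. Let $U_k$ record the type and the sign. The case $\kappa=0$ means no side information.

Define

$$f_K(t,h)=\frac2KI(\beta;Y\mid O,U),\qquad C=\operatorname{Cov}(OB\beta\mid Y,O,U),\qquad m_i=\mathbb EC_{ii}.$$

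We write $\operatorname{av}$ for an average over $i\le K$. The symbol $\lesssim$ hides constants that are uniform in $K$, in $i$, and over bounded sets of $(t,h)$.

We use the following formulas [Payaró and Palomar (2009), Reeves, Pfister and Dytso (2018)]. Let $\xi$ be a random vector with four moments. Then $S\mapsto I(\xi;S^{1/2}\xi+Z)$ is twice continuously differentiable on positive semidefinite matrices. If $C_S$ is the posterior covariance, its first and second derivatives in a symmetric direction $E$ are

$$\tfrac12\mathbb E\operatorname{tr}(C_SE)\qquad\text{and}\qquad-\tfrac12\mathbb E\operatorname{tr}(C_SEC_SE).\tag{4}$$

Hence $f_K$ is concave, and

$$u_K:=\partial_hf_K=\operatorname{av}m_i,\qquad z_K:=\partial_tf_K=\operatorname{av}\lambda_im_i.$$

Each $m_i$ is nonincreasing in $t$ and $h$, and $D_{ii}m_i\le1$. By Jensen's inequality, $\mathbb EC_{ii}^3\le\mathbb E(OB\beta)_i^6\lesssim1$.

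LEMMA A.1. *For all $i,j$,*

$$m_j-m_i=t(\lambda_i-\lambda_j)\,\mathbb E(C_{ii}C_{jj}+C_{ij}^2).\tag{5}$$

PROOF. If $D_{ii}=D_{jj}$, both sides vanish by symmetry. Otherwise put $\delta=D_{jj}-D_{ii}$ and $\Omega=E_{ij}-E_{ji}$, where the $E_{ij}$ are matrix units. By Haar invariance, the average information is constant along the curve

$$e^{s\Omega}De^{-s\Omega}=D+s\delta(E_{ij}+E_{ji})+s^2\delta(E_{ii}-E_{jj})+O(s^3).$$

By (4), its second derivative at zero is $\delta(m_i-m_j)-\delta^2\mathbb E(C_{ii}C_{jj}+C_{ij}^2)$. This must vanish. $\square$

For $\Phi\in\{I,\Lambda\}$, put

$$q_i^\Phi=K^{-1}\mathbb E\{C_{ii}\operatorname{tr}(\Phi C)+(C\Phi C)_{ii}\}\ge0.$$

Averaging (5) over $j$ gives

$$u_K-m_i=t(\lambda_iq_i^I-q_i^\Lambda).\tag{6}$$

The next two lemmas show that the $q_i^\Phi$ factorize.

LEMMA A.2. *The information density $\iota=\log\{p(Y\mid\beta,O)/p(Y\mid O,U)\}$ satisfies $\operatorname{Var}\iota\lesssim K$.*

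PROOF. Put $M=D^{1/2}OB$. Then $\iota=-\|Z\|^2/2-\psi$, where

$$\psi=\log\int e^{-\|Y-M\beta'\|^2/2}\,\mathbb P(d\beta'\mid U).$$

Let $\langle\cdot\rangle$ denote the posterior average over $\beta'$. The pair $(\beta',Y-M\beta')$ has the same law as $(\beta,Z)$. Put $\bar Z=\langle Y-M\beta'\rangle=\mathbb E(Z\mid Y,O,U)$. By tensorization of variance, it suffices to treat each independent source of randomness separately.

The gradient of $\psi$ in $Z$ is $-\bar Z$. The Gaussian Poincaré inequality gives a contribution of at most $K$.

The squared gradient in $O$ is $\lesssim\langle\|Y-M\beta'\|^2\|\beta-\beta'\|^2\rangle$, which has mean $\lesssim K^2$. The Poincaré constant of $SO(K)$ is $O(1/K)$ [Anderson, Guionnet and Zeitouni (2010), Section 4.4]. The contribution is $\lesssim K$.

Changing one $U_k$ multiplies the conditional prior density by a factor in $[1/9,9]$, so it changes $\psi$ by $O(1)$. By the Efron–Stein inequality, the auxiliary randomness in $U$ contributes $\lesssim K$.

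Finally, replace $\beta$ by $\beta+v$, by resampling one coordinate under (C1) or transposing two under (C2). Jensen's inequality shows that the new value $\psi'$ satisfies

$$\psi-\psi'\le v^tM^t\bar Z+\tfrac12\|Mv\|^2+O(1).$$

Here $v$ has at most two nonzero coordinates, with bounded fourth moments. Also $\mathbb E(M^t\bar Z)_k^4\le\mathbb E(M^tZ)_k^4\lesssim1$. By symmetry,

$$\mathbb E(\psi-\psi')^2=2\mathbb E(\psi-\psi')_+^2\lesssim1.$$

Under (C1), apply the Efron–Stein inequality. Under (C2), apply the inequality $\operatorname{Var}F\le(2K)^{-1}\sum_{k<l}\mathbb E(F-F^{kl})^2$ for uniform permutations, where $F^{kl}$ is $F$ after a transposition [Diaconis and Shahshahani (1981)]. $\square$

For $0<s\le1$, define the nonnegative quantities

$$\Delta^I(s)=u_K-\frac{f_K(t,h+s)-f_K(t,h)}s,\qquad \Delta^\Lambda(s)=z_K-\frac{f_K(t+s,h)-f_K(t,h)}s.$$

Put $e^I=\operatorname{av}|q_i^I-m_iu_K|$ and $e^\Lambda=\operatorname{av}|q_i^\Lambda-m_iz_K|$.

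LEMMA A.3. *For $\Phi\in\{I,\Lambda\}$, we have $e^\Phi\lesssim\{\Delta^\Phi(s)+1/(s\sqrt K)\}^{1/4}$.*

PROOF. Put $a=K^{-1}\operatorname{tr}(\Phi C)$ and $a_1=K^{-1}\|\Phi^{1/2}C\Phi^{1/2}\|_{\rm op}$. Consider a further observation $Y'=(s\Phi)^{1/2}OB\beta+Z'$, with independent noise. Let $T$ be $2/(sK)$ times the mutual information between $\beta$ and $Y'$ under the posterior. Then $\mathbb ET=\mathbb Ea-\Delta^\Phi(s)$.

We have $T=2(sK)^{-1}\mathbb E(\iota'-\iota\mid Y,O,U)$, where $\iota'$ is the information density of $(Y,Y')$. By sufficiency, $\iota'$ is the information density for the matrix $D+s\Phi$. Lemma A.2 gives $\mathbb E|T-\mathbb ET|\lesssim1/(s\sqrt K)$.

Since the normal law maximizes entropy for a given covariance,

$$T\le\frac{\log\det(I+s\Phi^{1/2}C\Phi^{1/2})}{sK}\le a-a_1+\frac{\log(1+sKa)}{sK}.$$

The last term has mean $\lesssim1/(s\sqrt K)$. Taking expectations bounds both $\mathbb Ea_1$ and $\mathbb E|a-T|$ by a multiple of $\Delta^\Phi(s)+1/(s\sqrt K)$. The same bound follows for $\mathbb E|a-\mathbb Ea|$.

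Finally,

$$e^\Phi\le\mathbb E\big\{K^{-1}\operatorname{tr}C\,(|a-\mathbb Ea|+a_1)\big\}.$$

All these variables have bounded third moments. Apply the Cauchy–Schwarz inequality and $\|\cdot\|_2\le\|\cdot\|_1^{1/4}\|\cdot\|_3^{3/4}$. $\square$

From (6) we obtain

$$\operatorname{av}\big|m_i(1-tz_K+t\lambda_iu_K)-u_K\big|\lesssim e^I+e^\Lambda.\tag{7}$$

LEMMA A.4. *Let $J_K(v)=\sup_{\gamma\ge0}\{f_K(0,\gamma)-\gamma v\}$. For fixed $t,h\ge0$ and fixed $\kappa$,*

$$f_K(t,h)-\min_{v\ge0}\{J_K(v)+hv+G(tv)\}\to0.$$

PROOF. The case $t=0$ is concave duality. For $t>0$, rescale $\Lambda$ so that $t=1$. The function $J_K$ vanishes for $v\ge u_K(0,0)$, so the minimum can be taken over a fixed bounded interval.

*Step 1: smoothing the Hamiltonian.* Sort the eigenvalues and set every $m$th one to zero. This changes $f_K$ by $O(1/m)$, and replaces $\nu$ by $(1-1/m)\nu+\delta_0/m$. As $m\to\infty$, the corresponding $c(u)$ converges pointwise to the original one. By dominated convergence, $G$ converges uniformly on bounded sets.

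We may therefore assume that a fraction at least $\delta>0$ of the eigenvalues vanish. Then $c(u)\ge\delta$ solves $\int(c+u\lambda)^{-1}d\nu=1$, and $H$ is smooth. Also $c_K:=1-tz_K\ge\delta$, because $t\lambda_im_i\le1$.

*Step 2: the Hamilton–Jacobi equation.* Put $\mathcal E_K(t,x)=z_K-H(tu_K)/t$, evaluated at $(t,x)$. We claim that, for every $x_0$,

$$\int_0^1\!\!\int_0^{x_0}|\mathcal E_K(t,x)|\,dx\,dt\to0.\tag{8}$$

By concavity, $\Delta^I(s)\le u_K(t,x)-u_K(t,x+s)$, so its integral is $O(s)$. The same holds for $\Delta^\Lambda(s)$. Taking $s=K^{-1/4}$ in Lemma A.3 shows that the right side of (7) tends to zero in $L^1(dt\,dx)$.

Divide the $i$th term in (7) by $c_K+t\lambda_iu_K\ge\delta$ and average. This gives

$$u_K\Big|1-\int\frac{\nu(d\lambda)}{c_K+tu_K\lambda}\Big|\to0\quad\text{in }L^1(dt\,dx).$$

Replacing the empirical spectrum by $\nu$ is justified because the integrands are uniformly bounded and Lipschitz. As a function of $c_K\in[\delta,1]$, the integral has derivative bounded away from zero, and it equals one at $c(tu_K)$. Hence

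$$u_K|c_K-c(tu_K)|=tu_K|\mathcal E_K|\to0\quad\text{in }L^1(dt\,dx).$$

Since $|\mathcal E_K|\le Lu_K\lesssim1$, (8) follows.

*Step 3: integration along curves.* Let $x(t)$, $0\le t\le1$, satisfy $x'=-a(t)$ with $0\le a\le L$, and $x(1)\in(h,h+\eta)$. Along this curve,

$$\frac d{dt}f_K(t,x(t))=\mathcal E_K+\frac{H(tu_K)}t-a(t)u_K.\tag{9}$$

For the upper bound, let $v$ be a minimizer in the statement and take $a(t)=H'(tv)$. By concavity of $H$, (9) is at most $\mathcal E_K+H(tv)/t-a(t)v$. Integration gives

$$f_K(1,x(1))\le f_K(0,x(0))-vx(0)+vx(1)+G(v)+\int_0^1|\mathcal E_K|\,dt.$$

The first two terms on the right sum to at most $J_K(v)$. Average over $x(1)$. The curves are translates of each other, so the error vanishes by (8).

For the lower bound, solve $x'=-H'(tu_K(t,x))$ backward from $t=1$. The function $x\mapsto H'(tu_K(t,x))$ is continuously differentiable and nondecreasing, since $f_K$ and $H$ are both concave. Therefore $\partial x(t)/\partial x(1)\ge1$. By a change of variables and (8), the average of $\int_0^1|\mathcal E_K|\,dt$ over $x(1)$ again tends to zero.

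For this curve, (9) is at least $\mathcal E_K+H(tv)/t-a(t)v$ for *every* $v\ge0$. Choose $v=u_K(0,x(0))$, so that $f_K(0,x(0))-vx(0)=J_K(v)$. Integration gives

$$f_K(1,x(1))\ge J_K(v)+hv+G(v)-\int_0^1|\mathcal E_K|\,dt.$$

Average over $x(1)$. In both bounds, let $K\to\infty$ and then $\eta\to0$, using that $f_K$ is uniformly Lipschitz. $\square$

PROOF OF THEOREM 1. The second statement is Lemma A.4 with $\kappa=0$. From now on $B=I$.

We claim that, for each $\gamma\ge0$ and $\kappa$,

$$K^{-1}I(\beta;\sqrt\gamma\beta+Z,U)\to I(b;\sqrt\gamma\,b+N,U_0),\tag{10}$$

where $U_0$ is the side information generated from $b$. Under (C1) there is equality.

Under (C2), couple $\beta$ to an i.i.d. sample $\tilde\beta$ from $\pi$ by optimally matching the pairs $(x,\mathbb I\{x\ne0\})$. Both empirical laws converge in quadratic Wasserstein distance to the same limit. Hence

$$\mathbb E\|\beta-\tilde\beta\|^2=o(K),\qquad \mathbb E\sum_k\{g_j(\beta_k)-g_j(\tilde\beta_k)\}^2=o(K)\quad\text{for each }j.\tag{11}$$

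By convexity, the Kullback–Leibler divergence between the laws of the observations under the two priors is $o(K)$.

The information in (10) equals $K\,\mathbb E\mathcal K(\beta_1)$ minus this divergence. Here $\mathcal K(x)$ is the divergence of the scalar observation given $b=x$ from its marginal under $\pi$. It is continuous in $(x,\mathbb I\{x\ne0\})$ and grows at most quadratically. This proves (10).

In Lemma A.4 the supremum over $\gamma$ may be restricted to $[0,\Gamma]$ for any $\Gamma>h+tL$. Indeed, wherever the restriction is active, both objectives are strictly decreasing in $v$. By (10) and the chain rule, $f_K(0,\cdot)$ converges pointwise, and so uniformly on $[0,\Gamma]$. For $\kappa=0$ we obtain

$$f_K(t,h)\to f(t,h):=\min_{u\ge0}\Big[\sup_{\gamma\ge0}\{i(\gamma)-\gamma u\}+hu+G(tu)\Big].\tag{12}$$

Take $(t,h)=(1,0)$. $\square$

PROOF OF THEOREM 2. *Step 1: mean squared error.* Let $\kappa=0$, $c_*=c(u_*)$ and $m_i^*=u_*/(c_*+\lambda_iu_*)$. By (3),

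$$\operatorname{av}m_i^*\to u_*,\qquad \operatorname{av}\lambda_im_i^*\to\gamma_*u_*.$$

As $(t,h)\to(1,0)$, all minimizers in (12) tend to $u_*$. In particular, the concave function $f(\cdot,0)$ is differentiable at $1$, with derivative $\gamma_*u_*$. Hence $z_K(1,0)\to\gamma_*u_*$, which is the second limit in (a). By Lemma A.3, also $e^\Lambda\to0$ at $(1,0)$.

Take a differentiability point $(t,h)$ of $f$ near $(1,0)$, with $t>1$ and $h>0$. Let $u$ be the minimizer there. Concavity gives $(z_K,u_K)\to(H(tu)/t,u)$, and Lemma A.3 gives $e^I,e^\Lambda\to0$. By (7),

$$\operatorname{av}\Big|m_i(t,h)-\frac u{c(tu)+t\lambda_iu}\Big|\to0.$$

Since $m_i(1,0)\ge m_i(t,h)$, letting $(t,h)\to(1,0)$ shows that $\operatorname{av}(m_i^*-m_i)_+\to0$ at $(1,0)$. Together with the limit of $z_K$, this gives $\operatorname{av}\lambda_i|m_i-m_i^*|\to0$.

It remains to treat small eigenvalues. By (6), $q_i^I\ge0$ and $e^\Lambda\to0$, we have $\operatorname{av}(c_*m_i-u_K)_+\to0$. For $\lambda_i\le\delta$ we have $m_i^*\ge u_*/c_*-O(\delta)$. Therefore

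$$u_K-u_*\le\frac{\nu[0,\delta]}{c_*}(u_K-u_*)_++O(\delta)+o(1).$$

Since $\nu\{0\}<c_*$, letting $\delta\to0$ gives $\limsup u_K\le u_*$. This proves (a), and also

$$\operatorname{av}|m_i-m_i^*|\to0.\tag{13}$$

*Step 2: marginals under vanishing side information.* Fix a test function. Choose a countable family $\{g_j\}$ containing it, the function $\mathbb I\{x\ne0\}/2$, and an affine rescaling of each truncation $\max\{-m,\min(x,m)\}$, $m\in\mathbb N$. Take the family closed under combinations $ag+a'g'$ with rational $a,a'\ge0$ and $a+a'\le1$.

Let $S_j(x)$ denote a fresh random sign with mean $g_j(x)$. Put $\chi_j(\gamma)=2I(b;S_j(b)\mid\sqrt\gamma\,b+N)$. These functions are continuous and uniformly bounded. Let $\mathcal D_K(\kappa)=2K^{-1}I(\beta;U\mid Y,O)$. The chain rule, Lemma A.4 and (10) give

$$\mathcal D_K(\kappa)\to\min_u\max_{0\le\gamma\le\Gamma}\Big\{i(\gamma)+\sum_j\kappa_j\chi_j(\gamma)-\gamma u+G(u)\Big\}-\min\Psi.$$

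At $\kappa=0$ the minimizer $u_*$ is unique, and the inner maximizer is unique and continuous in $u$. Along any ray $\kappa=s\kappa^0$, the limit is therefore

$$s\sum_j\kappa_j^0\chi_j(\gamma_*)+o(s).\tag{14}$$

For the upper bound in (14), fix $u=u_*$. For the lower bound, insert the unperturbed maximizer at the perturbed minimizer, which tends to $u_*$.

Let $\mathscr G=\sigma(Y,O,U_2,\dots,U_K)$. By exchangeability,

$$\partial\mathcal D_K/\partial\kappa_j=2I(\beta_1;S_j(\beta_1)\mid\mathscr G).$$

This is nonincreasing in $\kappa_j$, because increasing $\kappa_j$ only adds information to $\mathscr G$.

Take $\kappa_j=s2^{-j}$. The derivative lies between the difference quotients obtained by doubling $\kappa_j$ and by setting it to zero. By (14), both quotients tend to $\chi_j(\gamma_*)$ as $K\to\infty$ and then $s\to0$. A diagonal argument gives $s=s_K\to0$ such that

$$I(\beta_1;S_j(\beta_1)\mid\mathscr G)\to I(b;S_j(b)\mid V)\qquad\text{for all }j.$$

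Put $x_K(g)=\mathbb E(g(\beta_1)\mid\mathscr G)$, $x(g)=\mathbb E(g(b)\mid V)$ and $\varphi(y)=\sum_{m\ge1}y^{2m}/\{2m(2m-1)\}$. The information on the left equals $\mathbb E\varphi(g_j(\beta_1))-\mathbb E\varphi(x_K(g_j))$, and similarly on the right. Hence, for $g,g'$ in the family and rational $a,a'$ as above,

$$\mathbb E\varphi\big(ax_K(g)+a'x_K(g')\big)\to\mathbb E\varphi\big(ax(g)+a'x(g')\big).$$

Pass to any subsequential limit law and compare power series in $(a,a')$. All mixed moments of even total order agree. The variables are bounded and nonnegative, so these moments determine the law. Thus $(x_K(g),x_K(g'))$ converges in distribution to $(x(g),x(g'))$.

*Step 3: removing the side information.* Let $\check\beta_1=\mathbb E(\beta_1\mid\mathscr G)$. Truncation changes $\beta_1$ by a uniformly small amount in $L^2$. By Step 2, $(x_K(g),\check\beta_1)$ converges in distribution to $(x(g),\mu(V))$, and $\mathbb E(\beta_1-\check\beta_1)^2\to u_*$. By Step 1,

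$$\mathbb E(\check\beta_1-\widehat\beta_1)^2=\mathbb E(\beta_1-\widehat\beta_1)^2-\mathbb E(\beta_1-\check\beta_1)^2\to0.$$

So $(x_K(g),\widehat\beta_1)$ has the same limit. For bounded continuous $\zeta$,

$$\mathbb E\,g(\beta_1)\zeta(\widehat\beta_1)=\mathbb E\,x_K(g)\zeta(\widehat\beta_1)\to\mathbb E\,g(b)\zeta(\mu(V)).$$

The test function was arbitrary, so (b) follows.

Taking $g(x)=\mathbb I\{x\ne0\}/2$, the continuous mapping theorem gives $2x_K(g)-\ell(\mu^{-1}(\widehat\beta_1))\to0$ in $L^1$. Conditioning on $(Y,O)$ gives (c). $\square$

PROOF OF THEOREM 3. By equivariance we may assume (C2). By Theorem 2 it then suffices to show that $\mathbb E\|\widehat\beta^*-\widehat\beta\|^2=o(K)$.

Let $\mathcal S=\{i:\lambda_i>0\}$, and keep only these coordinates of $Y$ and $Z$. By (D3), $|\mathcal S|/K\to\varrho:=1-\nu\{0\}$. Put

$$\theta=\varrho-\gamma_*u_*=c_*-\nu\{0\}>0.$$

Let $\beta'$ be drawn from the posterior under (2), and write $\langle\cdot\rangle$ for the average over $\beta'$. Define

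$$x=O(\beta-\beta'),\qquad r_i=Y_i-\sqrt{\lambda_i}(O\beta')_i=\sqrt{\lambda_i}\,x_i+Z_i\quad(i\in\mathcal S).$$

Since $\|x\|\le2R\sqrt K$, the normalized quadratic forms below have bounded moments of every order.

*Step 1: two concentration statements.* Given $O$, let $q$ be the marginal density of $Y$ under (2). Let $p_a$ be the true density of $Y_a=\Lambda^{1/2}O\beta+aZ$.

Restrict $Q$ to the quadratic Wasserstein ball $\mathcal B$ of radius $\delta$ about $\pi$, which has positive $Q$-mass. Convexity of divergence and (11) give

$$\mathrm{KL}(p_1\|q)\le-\log Q(\mathcal B)+L\delta^2K+o(K).$$

Thus the divergence is $o(K)$, and $\log q(Y)=\log p_1(Y)+o_P(K)$. By Markov's inequality, any density $q'$ satisfies $\log q'(Y_a)\le\log p_a(Y_a)+O_P(1)$.

First take $a=1$, and let $q'$ be the marginal density under (2) with noise variances $(1+s\phi_i)^{-1}$. Here $\phi_i=1$ or $\phi_i=1/\lambda_i$. For small $s$ of either sign,

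$$\big\langle e^{-s\sum\phi_ir_i^2/2}\big\rangle\le e^{o_P(K)}\prod_i(1+s\phi_i)^{-1/2}.$$

Next take $a=1+s$ and $q'=q$. By Lemma A.2 and (12),

$$K^{-1}\log p_a(Y_a)\to-\tfrac\varrho2\log(2\pi ea^2)-\tfrac12f(a^{-2},0)$$

in probability, where $2\pi e$ is the usual numerical constant. The limit has derivative $-\theta$ at $a=1$. Therefore

$$\big\langle e^{-s\,r^tZ-s^2\|Z\|^2/2}\big\rangle=\frac{q(Y_a)}{q(Y)}\le e^{K(-s\theta+o(s))+o_P(K)}.$$

Chernoff's bound, with small $s$ of both signs, now gives

$$K^{-1}\sum_{i\in\mathcal S}\phi_i(r_i^2-1)\to0,\qquad K^{-1}r^tZ\to\theta,\tag{15}$$

in probability and hence in $L^2$.

*Step 2: the row space.* Put $\bar r=\langle r\rangle$. Stein's identity gives $\mathbb E\bar r_iZ_i=1-\mathbb E(\langle r_i^2\rangle-\bar r_i^2)$. With (15), this yields

$$K^{-1}\mathbb E\|\bar r\|^2\to\theta,\qquad K^{-1}\mathbb E\|\bar r-Z\|^2\to\varrho-\theta=\gamma_*u_*.$$

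By Theorem 2(a), the last limit is also that of the oracle residual $r^\circ=\mathbb E(Z\mid Y,O)$. Pythagoras' identity gives $\mathbb E\|\bar r-r^\circ\|^2=o(K)$. By (D3) and (13),

$$K^{-1}\sum_{i\in\mathcal S}\mathbb E\langle x_i\rangle^2=K^{-1}\sum_{i\in\mathcal S}m_i+o(1)\to u_*\theta/c_*.\tag{16}$$

*Step 3: the null space.* Fix $i\in\mathcal S$ and $j\notin\mathcal S$. Replace $O$ by $e^{s\Omega}O$, with $\Omega$ as in Lemma A.1, holding $(\beta,Z)$ fixed. The mean of $\log q(Y)$ does not depend on $s$. Since $\dot x_i=x_j$ and $\dot x_j=-x_i$, setting the second derivative to zero gives

$$\mathbb E\langle r_ix_j\rangle^2=\mathbb E\langle(r_i^2-1)x_j^2\rangle+\lambda_i^{-1}\mathbb E\langle r_i^2-r_iZ_i\rangle.\tag{17}$$

Sum over these $i,j$ and divide by $K^2$. The first term on the right vanishes in the limit by (15). For the second, use (15), $\mathbb E\|\bar r-r^\circ\|^2=o(K)$ and $\mathbb Er_i^\circ Z_i=1-\lambda_im_i$. By (16), it tends to $\nu\{0\}u_*\theta/c_*$.

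Let $x_{\mathcal N}=(x_j)_{j\notin\mathcal S}$. By the Cauchy–Schwarz inequality, the left side is at least

$$K^{-2}\,\mathbb E\frac{\|\langle(r^tr^\circ)\,x_{\mathcal N}\rangle\|^2}{\|r^\circ\|^2}.$$

Given the data, $\beta'$ is independent of $Z$. So $r^tr^\circ=\mathbb E(r^tZ\mid Y,O,\beta')$, and (15) gives $r^tr^\circ/K\to\theta$ in $L^2$. Averaging over $\beta'$ and using Step 2 gives $\|r^\circ\|^2/K\to\theta$ in probability. The last display is thus at least $\theta K^{-1}\mathbb E\|\langle x_{\mathcal N}\rangle\|^2-o(1)$. Hence

$$K^{-1}\mathbb E\|\langle x_{\mathcal N}\rangle\|^2\le\nu\{0\}u_*/c_*+o(1).$$

Adding (16) gives $K^{-1}\mathbb E\|\widehat\beta^*-\beta\|^2\le u_*+o(1)$. Theorem 2(a) and Pythagoras' identity now give $\mathbb E\|\widehat\beta^*-\widehat\beta\|^2=o(K)$. $\square$

PROOF OF THEOREM 4. Part (a) follows from Theorem 3, because $\mu(V)$ has no atoms.

The odds $\ell(v)/(1-\ell(v))$ are a positive mixture of exponential functions of $v$, and so are convex. Thus $\{v:\ell(v)\le1/2\}$ is an interval, possibly empty or unbounded. Its image under $\mu$ attains the value in (b).

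Any equivariant procedure has risk at least the Bayes risk under (C2). That risk is $K\,\mathbb E\min(p_1,1-p_1)$, where $p_1=\mathbb P(\beta_1\ne0\mid Y,X)$. Theorem 2(b) and (c) give the lower bound in (b).

For (c), the diagonal entry $(O^t\Lambda^{-1}O)_{11}$ tends to $1/\gamma_O$ in probability. Under (C2), the pair $(\mathbb I\{\beta_1\neq0\},\widehat Z_1)$ therefore converges in distribution to $(\mathbb I\{b\ne0\},\sqrt{\gamma_O}\,b+N)$. Also, $\mu(V)\in A_\alpha$ exactly when $|V|<z$. This gives the false positive rates and the stated limit. The limit is positive because $\gamma_*>\gamma_O$ and $\mathbb P\{|y+N|<z\}$ is strictly decreasing in $|y|$. $\square$

## REFERENCES

Abraham, K., Castillo, I. and Roquain, E. (2024). Sharp multiple testing boundary for sparse sequences. *Ann. Statist.* **52**.

Ahn, T., Lin, L. and Mei, S. (2022). Near-optimal multiple testing in Bayesian linear models with finite-sample FDR control. arXiv preprint.

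Anderson, G. W., Guionnet, A. and Zeitouni, O. (2010). *An Introduction to Random Matrices*. Cambridge Univ. Press.

Barbier, J., Krzakala, F., Macris, N., Miolane, L. and Zdeborová, L. (2019). Optimal errors and phase transitions in high-dimensional generalized linear models. *Proc. Natl. Acad. Sci. USA* **116**.

Barbier, J. and Macris, N. (2019). The adaptive interpolation method: A simple scheme to prove replica formulas in Bayesian inference. *Probab. Theory Related Fields* **174**.

Barbier, J., Macris, N., Maillard, A. and Krzakala, F. (2018). The mutual information in random linear estimation beyond i.i.d. matrices. In *Proc. IEEE Int. Symp. Inform. Theory*.

Castillo, I., Schmidt-Hieber, J. and van der Vaart, A. (2015). Bayesian linear regression with sparse priors. *Ann. Statist.* **43**.

Chen, H.-B., Mourrat, J.-C. and Xia, J. (2022). Statistical inference of finite-rank tensors. *Ann. H. Lebesgue* **5**.

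Datta, S. (1991). Asymptotic optimality of Bayes compound estimators in compact exponential families. *Ann. Statist.* **19**.

Diaconis, P. and Shahshahani, M. (1981). Generating a random permutation with random transpositions. *Z. Wahrsch. Verw. Gebiete* **57**.

Guo, D., Shamai, S. and Verdú, S. (2005). Mutual information and minimum mean-square error in Gaussian channels. *IEEE Trans. Inform. Theory* **51**.

Guo, D. and Verdú, S. (2005). Randomly spread CDMA: Asymptotics via statistical physics. *IEEE Trans. Inform. Theory* **51**.

Ishwaran, H. and Rao, J. S. (2005). Spike and slab variable selection: Frequentist and Bayesian strategies. *Ann. Statist.* **33**.

Jiang, W. and Zhang, C.-H. (2009). General maximum likelihood empirical Bayes estimation of normal means. *Ann. Statist.* **37**.

Li, Y., Fan, Z., Sen, S. and Wu, Y. (2024). Random linear estimation with rotationally-invariant designs: Asymptotics at high temperature. *IEEE Trans. Inform. Theory* **70**.

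Montanari, A. (2008). Estimating random variables from random sparse observations. *Eur. Trans. Telecommun.* **19**.

Mourrat, J.-C. (2021). Hamilton–Jacobi equations for mean-field disordered systems. *Ann. H. Lebesgue* **4**.

Mukherjee, S., Sen, B. and Sen, S. (2023). A mean field approach to empirical Bayes estimation in high-dimensional linear regression. arXiv preprint.

Payaró, M. and Palomar, D. P. (2009). Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels. *IEEE Trans. Inform. Theory* **55**.

Rangan, S., Schniter, P. and Fletcher, A. K. (2019). Vector approximate message passing. *IEEE Trans. Inform. Theory* **65**.

Reeves, G. (2017). Additivity of information in multilayer networks via additive Gaussian noise transforms. In *Proc. 55th Allerton Conference*.

Reeves, G. and Pfister, H. D. (2019). The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. *IEEE Trans. Inform. Theory* **65**.

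Reeves, G., Pfister, H. D. and Dytso, A. (2018). Mutual information as a function of matrix SNR for linear Gaussian channels. In *Proc. IEEE Int. Symp. Inform. Theory*.

Robbins, H. (1951). Asymptotically subminimax solutions of compound statistical decision problems. In *Proc. Second Berkeley Symp. Math. Statist. Probab.*

Takeda, K., Uda, S. and Kabashima, Y. (2006). Analysis of CDMA systems that are characterized by eigenvalue spectrum. *Europhys. Lett.* **76**.

Tanaka, T. (2002). A statistical-mechanics approach to large-system analysis of CDMA multiuser detectors. *IEEE Trans. Inform. Theory* **48**.

Tulino, A. M., Caire, G., Verdú, S. and Shamai, S. (2013). Support recovery with sparsely sampled free random matrices. *IEEE Trans. Inform. Theory* **59**.

Weinstein, A., Wallin, J., Yekutieli, D. and Bogdan, M. (2019). Nonparametric shrinkage estimation in high dimensional generalized linear models via Polya trees. arXiv preprint, later revised.
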